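\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bB}{\mathbf B}
\newcommand{\pr}{\mathsf p}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
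\DeclareMathOperator{\re}{Re}

\title[The inverse Maxwell problem]{Low regularity uniqueness for the inverse Maxwell problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that electromagnetic Cauchy data at one frequency determine the permittivity, conductivity and permeability of an isotropic body whenever these parameters are H\"older continuous of some order $\alpha>1/2$. The body is a bounded Lipschitz domain in $\R^3$, and we assume neither smallness of the parameters nor knowledge of their boundary values. This extends the theorems of Caro--Zhou for $C^1$ parameters and of Pichler for Lipschitz parameters. The proof uses no complex geometric optics solutions. It follows the scheme of Railo and Zimmermann for the fractional conductivity equation, which combines a Liouville reduction in spaces of Sobolev multipliers with a pointwise relation between solutions. Nonlocal unique continuation is replaced by a division theorem for entire functions that is stable under rough perturbations.
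\end{abstract}

\maketitle

\section{Introduction}

This article concerns the inverse boundary value problem for the time-harmonic Maxwell equations when the material parameters have less than one derivative. The problem is the electromagnetic version of Calder\'on's problem \cite{Cal80} and was formulated by Somersalo, Isaacson and Cheney \cite{SIC92}. The standard proof of global uniqueness has three steps \cite{OS96}. The fields are multiplied by the square roots of the parameters (the \emph{Liouville reduction}), the system is embedded in a matrix Schr\"odinger equation, and complex geometric optics (CGO) solutions are inserted in an integral identity. We keep the first step and replace the other two.

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with outer normal $\nu$, and fix a frequency $\omega>0$. We call $(\gamma,\mu)$ \emph{admissible} if $\gamma,\mu\in C(\overline\Omega;\C)$ have positive real parts. In the physical model, $\mu$ is the permeability and $\gamma=\varepsilon+i\sigma/\omega$, where $\varepsilon$ is the permittivity and $\sigma$ the conductivity. The electric and magnetic fields satisfy
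\begin{equation}\label{eq:maxwell}
\begin{split}
\curl H+i\omega\gamma E&=0\quad\text{in }\Omega,\\
\curl E-i\omega\mu H&=0\quad\text{in }\Omega.
\end{split}
\end{equation}
The measurements form the \emph{Cauchy data set}
\[
\mathcal C(\gamma,\mu):=\{(\nu\times E,\nu\times H)\,;\,E,H\in H(\curl,\Omega)\text{ solve \eqref{eq:maxwell}}\}.
\]
Two fields have the same tangential trace exactly when their difference lies in $H_0(\curl,\Omega)$, the closure of $C_c^\infty(\Omega;\C^3)$ in $H(\curl,\Omega)$. If $\omega$ is not a resonant frequency, then $\mathcal C(\gamma,\mu)$ is the graph of the admittance map. The \emph{inverse Maxwell problem} asks whether $\mathcal C(\gamma,\mu)$ determines $\gamma$ and $\mu$.

\subsection{Regularity theory for the inverse Maxwell problem and the Lipschitz barrier}

Sun and Uhlmann proved uniqueness for parameters close to constants \cite{SuU92}, and Colton and P\"aiv\"arinta treated the scattering problem with constant permeability \cite{CP92}. Global uniqueness is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS93}, and the proof was simplified in \cite{OS96}.

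Later improvements followed the progress on the scalar conductivity equation. For that equation, the theorem of Sylvester and Uhlmann \cite{SyU87} was extended to $C^1$ conductivities by Haberman and Tataru \cite{HT13} and to Lipschitz conductivities by Caro and Rogers \cite{CR16}. Caro and Zhou obtained the $C^1$ result for Maxwell's equations \cite{CZ14}. The strongest earlier result known to us is the following.

\begin{theorem}[Pichler \cite{Pic18}]
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. Suppose that $\varepsilon_j,\mu_j>0$ and $\sigma_j\geq0$ are Lipschitz continuous in $\overline\Omega$ for $j=1,2$, and that the two triples agree on $\partial\Omega$. If their Cauchy data sets coincide, then they agree in $\Omega$.
\end{theorem}

The scalar theory has since moved past the Lipschitz class. For $W^{1,n}$ conductivities we refer to \cite{Hab15,CJLT26b}. Jeznach proved unique continuation for scalar $C^\alpha$ conductivities with $\alpha>2/3$ and asked about the inverse problem in H\"older classes \cite{Jez25}. The recent preprint \cite{Pre26} proves scalar uniqueness in three dimensions for $\alpha>(37-2\sqrt{134})/17\approx0.81$. For bounded measurable conductivities, a counterexample is given in \cite{OAI26b}. We are not aware of a uniqueness theorem for \eqref{eq:maxwell} in any H\"older class of order less than one.

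\subsection{Main results}

We show that slightly more than half a derivative is enough.

\begin{theorem}[Global uniqueness]\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $\omega>0$ and $1/2<\alpha<1$. Assume that $(\gamma_1,\mu_1)$ and $(\gamma_2,\mu_2)$ are admissible and that $\gamma_j,\mu_j\in C^{\alpha}(\overline\Omega)$. Then $\mathcal C(\gamma_1,\mu_1)=\mathcal C(\gamma_2,\mu_2)$ if and only if $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$ in $\overline\Omega$.
\end{theorem}

The parameters may be nowhere differentiable, both may be complex, and the frequency may be resonant. By the Sobolev embedding, the theorem also covers $W^{1,p}$ parameters with $p>6$. Their boundary values need not be known, because we recover them under the sole assumption of continuity (Theorem~\ref{thm:boundary}).

Theorem~\ref{thm:main} is proved in Section~\ref{sec:uniqueness}. The proof of the main estimate, Proposition~\ref{prop:concentration}, occupies Section~\ref{sec:division}.

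\subsection{On the contributions of this work}

Our starting point is the work of Railo and Zimmermann on the fractional conductivity equation \cite{RZ22}, from which we take two ideas. First, derivatives of the coefficient only need to be Sobolev multipliers, and the Liouville reduction can be carried out with mollified coefficients (see also Brown \cite{Bro96}). Second, instead of using special solutions or Runge approximation, one can show that equal data force the relation $\gamma_1^{1/2}u_1=\gamma_2^{1/2}u_2$ between solutions. This relation is also central in \cite{UZ26}. Its electromagnetic analogue is
\begin{equation}\label{eq:relation}
\gamma_1^{1/2}E_1=\gamma_2^{1/2}E_2,\qquad \mu_1^{1/2}H_1=\mu_2^{1/2}H_2.
\end{equation}
We prove \eqref{eq:relation} in the form of an operator identity (Lemma~\ref{lem:relation}), and uniqueness follows at once.

In \cite{RZ22} the relation comes from unique continuation for the fractional Laplacian, which has no local counterpart. We obtain it from intertwining operators. Equal Cauchy data give operators that intertwine the two systems exactly, but with no useful bounds. The Liouville reduction gives explicit operators whose kernels lie within distance $r$ of the diagonal, but which intertwine only approximately. Proposition~\ref{prop:concentration} says that the exact operators can be modified, without losing exactness, until they are close to the explicit ones. We then let $r\to0$.

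Kernels that solve one equation in each variable and are pushed towards the diagonal appear in the work of OpenAI on the smooth anisotropic Calder\'on problem \cite{OAI26a}, and in \cite{CJLT26a}. Those works continue Green kernels and estimate them on shrinking spheres. Our estimate is proved on the Fourier--Laplace side. It is a uniform version of the division theorem behind the Ehrenpreis--Palamodov fundamental principle, and we follow H\"ormander's passage from local to global division \cite[Chapter~VII]{Hor90}. As in \cite{CR16}, convexity of a weight absorbs large coefficients. The new point is that the division gains one derivative \emph{along the diagonal}. This allows perturbations that only map $H^{1/2}$ to $H^{-1/2}$.

A further difficulty is that \eqref{eq:maxwell} is not elliptic. We enlarge it to a Dirac system in the manner of \cite{Pic84,OS96}, but the measurements do not give the Cauchy data of the enlarged system. The intertwining operators therefore contain a first order projection onto Maxwell fields and have size $1/r$. We control them only up to $o(1/r)$, whereas \eqref{eq:relation} is a statement about terms of size one. These terms are recovered from the action of the operators on gradient fields.

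\subsection{Further discussion and open problems}

The condition $\alpha>1/2$ is needed for the multiplier estimates and for the choice of $\beta$ in Section~\ref{sec:weights}. We do not prove that it is necessary.

\begin{question}
Does Theorem~\ref{thm:main} hold for $\alpha=1/2$? Does it fail for smaller exponents?
\end{question}

The Liouville reduction uses that the two equations in \eqref{eq:maxwell} have scalar coefficients. Smooth chiral media were treated by McDowall \cite{McD00}.

\begin{question}
Do the Cauchy data determine a chiral medium with $C^\alpha$ parameters, $\alpha>1/2$?
\end{question}

\section{Preliminaries}

\subsection{Basic notation}

Throughout, $1/2<\alpha<1$. The dot product and the pairing $\ip{\cdot}{\cdot}$ are bilinear. We write $\cF u(\eta)=\int e^{-ix\cdot\eta}u\,dx$ and $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$, and $B_R$ is the ball of radius $R$ about the origin in $\R^3$. The space $C^\alpha$ consists of the bounded H\"older functions. We use freely that $C_c^\alpha\subset H^{1/2}$ and that multiplication by $u\in C^\alpha$ has norm at most $C\norm u_{C^\alpha}$ on $H^{1/2}$ and $H^{-1/2}$. Both facts follow from the Gagliardo seminorm and duality.

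We fix a radial $\kappa\in C_c^\infty(B_1)$ with integral one. For $0<r\leq1$ we put $\kappa_r=r^{-3}\kappa(\cdot/r)$ and use the same symbol for convolution with $\kappa_r$.

An operator $T$ on vector valued functions is identified with its kernel through $\ip{TU}{W}=\ip{T}{W(x)\otimes U(y)}$. A superscript $x$ means that an operator acts on the variable $x$ and the first tensor factor of a kernel. The superscript $y$ refers to $y$ and the second factor. Thus $P\circ T$ has kernel $P^xT$, and $T\circ P$ has kernel $P^yT$ if $P$ is formally symmetric.

\subsection{Sobolev multipliers}

Let $V=\sum_nV_n$, $n=1,2,4,\dots$, be the Littlewood--Paley decomposition on $\R^3$, with $\cF V_n$ supported in $\{n/2\leq|\eta|\leq2n\}$ for $n\geq2$. We denote by $\cV$ the space of tempered distributions with
\[
\norm V_{\cV}:=\sup_n n^{\alpha-1}\norm{V_n}_{L^\infty}<\infty.
\]
It contains $L^\infty$, and $\norm{\nabla g}_{\cV}\leq C\norm g_{C^\alpha}$.

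\begin{lemma}[Sobolev multiplier property]\label{lem:multiplier}
Let $1\leq\rho\leq\tau$, $\eta_*\in\R^3$ and
\[
m(\eta):=\Big(1+\frac{\min(|\eta-\eta_*|,\tau)}{\rho}\Big)\Big(1+\frac{|\eta|}{\tau}\Big).
\]
If $V\in\cV$, then the series of multiplication operators $\sum_nV_n$ converges in norm from $H^{1/2}$ to $H^{-1/2}$, and
\[
\norm{m^{-1/2}\cF(Vu)}_{L^2}\leq C_\alpha\,\rho^{1-\alpha}\norm V_{\cV}\norm{m^{1/2}\cF u}_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $n\geq2$. The open balls of radius $n/4$ about $\eta_*$ and $0$ divide frequency space into at most four pieces. Multiplication by $V_n$ does not couple two pieces that lie in the same ball. For any other pair of pieces $\mathcal O,\mathcal O'$, possibly equal,
\[
\inf_{\mathcal O}m\cdot\inf_{\mathcal O'}m\geq\Big(1+\frac{\min(n/4,\tau)}\rho\Big)\Big(1+\frac n{4\tau}\Big)\geq\frac n{4\rho}.
\]
Since also $m\geq1$, the norm of $V_n$ between the two weighted spaces is at most $Cn^{1-\alpha}\min(1,(\rho/n)^{1/2})\norm V_{\cV}$. As $1/2<\alpha<1$, the sum over dyadic $n$ is at most $C_\alpha\rho^{1-\alpha}\norm V_{\cV}$. Finally, $m\approx\langle\eta\rangle$ when $\rho=\tau=1$.
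\end{proof}

This product agrees with the usual one for $u\in C_c^\infty$. By density it is local and commutes with multiplication by smooth functions. On functions supported in a fixed compact set, $V\colon H^{1/2}\to H^{-1/2}$ is compact, because each $V_n$ is. If $g\in C^\alpha$ and $u\in H^{1/2}$, then $\nabla(e^gu)=e^g(\nabla u+u\nabla g)$. To see this, mollify $g$ and use convergence in $C^{\alpha'}$ with $1/2<\alpha'<\alpha$.

\subsection{Direct problem}

We write $F=(E,H)\in\C^6$ and $\Curl F:=(\curl H,\curl E)$. Diagonal $2\times2$ matrices act on pairs of vectors and on pairs of scalars, and $\nabla$ and $\Div$ act on each member of a pair. Put
\[
g:=\diag(\log\gamma,\log\mu),\qquad c_0:=i\omega\diag(1,-1),\qquad c:=c_0e^g.
\]
Then \eqref{eq:maxwell} reads $\cM F=0$, where $\cM:=\Curl+c$ is formally symmetric. In the rest of this subsection $g$ is any diagonal matrix function in $C_c^\alpha(\R^3)$.

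\begin{lemma}[Interior regularity]\label{lem:regularity}
If $F\in H^{-1/2}_{\rm loc}$ solves $\cM F=0$ in an open set, then $F\in H^{1/2}_{\rm loc}$ there.
\end{lemma}

\begin{proof}
Let $u=\phi E$, where $\phi$ is a cutoff supported in a small ball about $x_0$. Since $\Div(\gamma E)=0$, both $\curl u$ and $\Div(\gamma u)$ belong to $H^{-1/2}$. Write $\gamma=\gamma(x_0)(1-h)$ near $\supp\phi$. If $1/2<\alpha'<\alpha$ and the ball is small, then $h$ can be chosen with small $C^{\alpha'}(\R^3)$ norm. We have
\[
(1-\Delta)u+\nabla\Div(hu)=u+\curl\curl u-\nabla\Div((1-h)u)\in H^{-3/2}.
\]
The operator $I+(1-\Delta)^{-1}\nabla\Div h$ is inverted by the same Neumann series on $H^{1/2}$ and on $H^{-1/2}$. Hence $u\in H^{1/2}$. The argument for $H$ is identical.
\end{proof}

For $(F,f)\in\C^6\times\C^2$ we define the enlarged operator
\begin{equation}\label{eq:dirac}
\cD(F,f):=\big(\cM F+c\nabla(c^{-1}f),\,-c^{-1}\Div(cF)\big).
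\end{equation}
Then $\cD=D+V$, where
\[
D(F,f)=(\Curl F+\nabla f,-\Div F),\qquad V(F,f)=(cF-f\nabla g,-\nabla g\cdot F).
\]
We have $D^2=-\Delta$, the entries of $V$ belong to $\cV$, and $\cD\colon H^{1/2}\to H^{-1/2}$ is bounded and symmetric. For $G$ with values in $\C^6$ and $\varphi\in C_c^\infty(\R^3;\C^2)$, set
\[
\iota F:=(F,0),\quad \pr(F,f):=(0,f),\quad \pi G:=(G,-c^{-1}\Div G),\quad \Phi\varphi:=(-\nabla\varphi,c\varphi).
\]
With $L:=\Delta+\nabla g\cdot\nabla$, the definition \eqref{eq:dirac} gives
\begin{equation}\label{eq:structure}
\cD\iota=\pi\cM,\qquad \cD\Phi\varphi=(0,L\varphi),\qquad \ip{\pi G}{\Phi\varphi}=0.
\end{equation}
The last identity holds whenever $G,\Div G\in H^{-1/2}_{\rm loc}$. When there are two media, we attach the index $j=1,2$ to $g,c,\cM,\cD,V,\pi,\Phi$ and $L$.

\subsection{Weighted spaces of kernels}\label{sec:weights}

Write $X=(x,y)\in\R^6$ and $\zeta=(\zeta_1,\zeta_2)=\xi+i\eta\in\C^6$, and let $\zeta_+=\xi_++i\eta_+:=\zeta_1+\zeta_2$. The Hilbert tensor product $\cH^{s,t}:=H^s\otimes H^t$ has the norm $\norm{\langle\eta_1\rangle^s\langle\eta_2\rangle^t\cF A}_{L^2}$. Let $\cE^{s,t}$ consist of the distributions $A$ with $e^{-\xi\cdot X}A\in\cH^{s,t}$ for every $\xi\in\R^6$. The Fourier--Laplace transform
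\[
\widehat A(\xi+i\eta):=\cF(e^{-\xi\cdot X}A)(\eta)
\]
identifies $\cE^{s,t}$ with the entire functions that are square integrable against $\langle\eta_1\rangle^{2s}\langle\eta_2\rangle^{2t}$ on every set $\{|\xi|\leq C\}$. This follows from \cite[Theorem~7.4.2]{Hor03} and the mean value inequality.

Fix $\beta$ with $1-\alpha<\beta<1/2$. For parameters $K\geq1$, $N\geq4$ and $0<r\leq1$, we use the coordinates $\Xi:=(r(\zeta_1-\zeta_2),\zeta_+)$ on $\C^6$ and define
\[
\rho:=(N^2+|\re\Xi|^2)^{1/2},\quad \tau:=\frac\rho r,\quad b:=\rho^\beta,\quad a:=\frac br,\quad \psi:=K\rho^{2-2\beta}.
\]
These functions depend only on $\xi$, and
\begin{equation}\label{eq:sizes}
|\xi_+|\leq\rho,\qquad |\xi_j|\leq\tau,\qquad 1\leq b\leq\rho/2,\qquad b\leq a\leq\tau/2.
\end{equation}
For $j=1,2$ we also set
\begin{gather*}
\lambda_j:=a+|\zeta_j|,\qquad d_j:=1+\frac{|\eta_j|}\tau,\qquad d_0:=1+\frac{\min(|\eta_+|,\tau)}\rho,\\
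v_0:=(d_0d_1d_2)^{-1/2},\qquad v_1:=(d_0d_1/d_2)^{1/2},\qquad v_2:=(d_0d_2/d_1)^{1/2}.
\end{gather*}
The factor $d_0$ measures one derivative along the diagonal $x=y$. For a positive weight $w$, let
\[
\norm F_w^2:=\int_{\C^6}|F|^2w^2e^{-2\psi}\,d\Xi,\qquad d\Xi=8r^3\,d\eta\,d(\re\Xi),
\]
and $\norm A_w:=\norm{\widehat A}_w$ for a kernel $A$. An entire function with finite norm for $w=v_1/\rho$, $v_2/\rho$ or $1/v_0$ is the transform of a kernel in $\cE^{1/2,-1/2}$, $\cE^{-1/2,1/2}$ or $\cE^{1/2,1/2}$, respectively. Because $\psi$ grows faster than linearly, $\norm A_{\rho v_1}<\infty$ for every compactly supported $A\in\cH^{1/2,-1/2}$. The same holds for $\rho v_2$ and $\cH^{-1/2,1/2}$.

For fixed $\xi$, take the Fourier transform in $y$ and apply Lemma~\ref{lem:multiplier} with $\eta_*=-\eta_2$. This gives
\begin{equation}\label{eq:slice}
\norm{v_0\cF(V(x)U)}_{L^2(d\eta)}\leq C_\alpha\rho^{1-\alpha}\norm V_{\cV}\norm{v_1\cF U}_{L^2(d\eta)}.
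\end{equation}
Both weights may be multiplied by any positive function of $(\xi,\eta_2)$. The symmetric estimate holds for $V(y)$ and $v_2$.

The ratios $d_1/d_2$ and $d_2/d_1$ are at most $1+|\eta_+|/\tau$, and $d_0(1+|\eta_+|/\tau)\leq4(1+|\eta_+|)$. Therefore
\begin{equation}\label{eq:diagonal}
\norm{v_j^{\pm1}\cF U}_{L^2(d\eta)}^2\leq C\norm{\langle\eta_+\rangle^{1/2}\cF U}^2_{L^2}\leq C\int_{\R^3}\norm{U(\cdot,\cdot-z)}_{H^{1/2}}^2\,dz
\end{equation}
for $j=1,2$. In the next two lemmas the constants may depend on $K$ and $N$, but not on $r$.

\begin{lemma}[Kernels near the diagonal]\label{lem:model}
Fix $R'>0$ and let $U$ be supported in $\{|x|\leq R',\ |x-y|\leq r\}$.
\begin{enumerate}[(i)]
\item If $|U|\leq r^{-3}$, then $\norm U_{v_0}\leq C$.
\item If $\norm{U(\cdot,\cdot-z)}_{C^\alpha}\leq r^{-3}$ for all $z$, then $\norm U_{\rho v_j}\leq C$ for $j=1,2$, and $\norm{V(x)U}_{v_0}+\norm{V(y)U}_{v_0}\leq C\norm V_{\cV}$.
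\end{enumerate}
\end{lemma}

\begin{proof}
For $y=x-z$ we have $\xi\cdot X=\xi_+\cdot x-\xi_2\cdot z$, and $|\xi_+|,|\xi_2\cdot z|\leq\rho$ on the support of $U$. In case (ii), \eqref{eq:diagonal} gives $\norm{v_j\cF(e^{-\xi\cdot X}U)}_{L^2}^2\leq Cr^{-3}e^{C\rho}$. Integrating in $\re\Xi$ proves the first bound, and \eqref{eq:slice} gives the second. For (i), use $v_0\leq1$ and Plancherel's theorem in the same way.
\end{proof}

\begin{lemma}[Testing kernels]\label{lem:testing}
Let $\phi,\phi'\in C_c^\alpha(\R^3)$, $V\in\cV$, $j\in\{1,2\}$ and $l\in\{1,2,3\}$. Then, whenever the right hand sides are finite,
\begin{align}
|\ip A{(y_l-x_l)\,\phi\otimes\phi'}|&\leq Cr\norm A_{v_j/\rho},\label{eq:testA}\\
|\ip Z{V\phi\otimes\phi'}|+|\ip Z{\phi\otimes V\phi'}|&\leq C\norm Z_{1/v_0}.\label{eq:testZ}
\end{align}
\end{lemma}

\begin{proof}
Let $\Gamma(X):=\int_{|\re\Xi|\leq1}e^{-\xi\cdot X}\,d(\re\Xi)$. For compactly supported $U$ in the relevant dual space,
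\[
\ip AU=\int_{|\re\Xi|\leq1}\ip{e^{-\xi\cdot X}A}{U/\Gamma}\,d(\re\Xi).
\]
On this set $\rho$ and $\psi$ are bounded, and the weights in the statement are even in $\eta$. Hence
\[
|\ip AU|\leq Cr^{-3/2}\norm A_w\sup_{|\re\Xi|\leq1}\norm{w^{-1}\cF(U/\Gamma)}_{L^2(d\eta)}.
\]
Since $\xi\cdot X=\re\Xi\cdot(\frac{x-y}{2r},\frac{x+y}2)$, the function $x\mapsto1/\Gamma(x,x-z)$ has $C^1$ norm at most $Ce^{-|z|/(4r)}$. The last integral in \eqref{eq:diagonal} is therefore $O(r^3)$ for $(\phi\otimes\phi')/\Gamma$ and $O(r^5)$ for $(y_l-x_l)(\phi\otimes\phi')/\Gamma$. The second bound gives \eqref{eq:testA}. The first, together with \eqref{eq:slice}, gives \eqref{eq:testZ}.
\end{proof}

\section{Low regularity uniqueness for the inverse Maxwell problem}\label{sec:uniqueness}

\subsection{Low regularity boundary determination}

Boundary determination for more regular parameters can be found in \cite{CLLZ21}. We give a short proof for continuous parameters, using singular harmonic functions in the spirit of \cite{Ale90}.

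\begin{theorem}[Boundary determination]\label{thm:boundary}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. If two admissible pairs have the same Cauchy data set, then they agree on $\partial\Omega$.
\end{theorem}

\begin{proof}
Let $\mathcal W:=H_0(\curl,\Omega)^2$, and let $\mathcal N_j$ be the space of $L^2(\Omega)$ solutions of $\cM_jF=0$. It is the annihilator of $\cM_j\mathcal W$ in $L^2(\Omega)$. Given $F_2\in\mathcal N_2$, there is $\widetilde F\in\mathcal N_1$ with $F_2-\widetilde F\in\mathcal W$, and $\cM_1(F_2-\widetilde F)=(c_1-c_2)F_2$. Hence
\begin{equation}\label{eq:alessandrini}
\int_\Omega(c_1-c_2)F_1\cdot F_2\,dx=0\qquad\text{for all }F_j\in\mathcal N_j.
\end{equation}

Decompose $W\in\mathcal W$ as $\nabla p+W'$ with $p\in H_0^1(\Omega)^2$ and $\Div W'=0$. The embedding $H_0(\curl,\Omega)\cap H(\Div,\Omega)\subset L^2(\Omega)$ is compact \cite{Web80}, so $W\mapsto W'$ is compact from $\mathcal W$ to $L^2$. Pair each of the two components of $\cM_jW$ with the corresponding component of $\nabla\overline p$. The curl terms vanish, and admissibility gives $\norm{\nabla p}_{L^2}\leq C(\norm{\cM_jW}_{L^2}+\norm{W'}_{L^2})$. Consequently,
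\[
\norm W_{\mathcal W}\leq C(\norm{\cM_jW}_{L^2}+\norm{W'}_{L^2}),
\]
and $\cM_j\colon\mathcal W\to L^2$ has closed range. By duality and the open mapping theorem,
\begin{equation}\label{eq:distance}
\dist_{L^2}(G,\mathcal N_j)\leq C\sup_{\norm W_{\mathcal W}\leq1}|\ip G{\cM_jW}|.
\end{equation}

Fix $x_0\in\partial\Omega$ and choose $x_n\notin\overline\Omega$ with $x_n\to x_0$. Let $u_n$ be the positive multiple of $|x-x_n|^{-1}$ with $\norm{\nabla u_n}_{L^2(\Omega)}=1$. By the cone condition and Fatou's lemma, $\int_\Omega|x-x_n|^{-4}dx\to\infty$. Thus $|\nabla u_n|^2dx$ converges to the unit mass at $x_0$, and $\nabla u_n\rightharpoonup0$ in $L^2(\Omega)$. For $G_n=(\nabla u_n,0)$ we obtain, uniformly for $\norm W_{\mathcal W}\leq1$,
\[
\ip{G_n}{\cM_jW}=\ip{G_n}{c_jW}=\ip{G_n}{c_j(x_0)W'}+o(1)=o(1).
\]
Here we used that $u_n$ is harmonic and that $W\mapsto W'$ is compact. By \eqref{eq:distance} and \eqref{eq:alessandrini}, $\int_\Omega(\gamma_1-\gamma_2)|\nabla u_n|^2dx\to0$, so $\gamma_1(x_0)=\gamma_2(x_0)$. The choice $G_n=(0,\nabla u_n)$ gives $\mu_1(x_0)=\mu_2(x_0)$.
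\end{proof}

\subsection{Intertwining kernels}\label{sec:setting}

For the rest of Section~\ref{sec:uniqueness}, we assume the hypotheses of Theorem~\ref{thm:main} and the equality of the Cauchy data sets. Choose $R$ with $\overline\Omega\subset B_R$ and extend $g_1$ to a diagonal matrix function in $C_c^\alpha(B_R)$. Set $g_2:=g_1$ outside $\Omega$. By Theorem~\ref{thm:boundary}, $g_2\in C_c^\alpha(B_R)$. After decreasing $\alpha$ slightly, we may assume that each $g_j$ is a limit in $C^\alpha$ of diagonal matrix functions in $C_c^\infty(B_R)$. We fix $\chi\in C_c^\infty(B_{R+3})$ with $\chi=1$ in $B_{R+2}$.

The next lemma is the only further use of the Cauchy data.

\begin{lemma}[Exact intertwining]\label{lem:exact}
For each $0<r\leq1$ there are $\C^8\otimes\C^8$ valued kernels $T^\sharp\in\cH^{1/2,-1/2}_{\rm loc}$ and $S^\sharp\in\cH^{-1/2,1/2}_{\rm loc}$ with the following properties.
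\begin{enumerate}[(i)]
\item $\cD_1^xT^\sharp=\cD_2^yS^\sharp$.
\item Outside a compact subset of $\R^6$, they agree with the kernels of
\[
\begin{pmatrix}\kappa_r&c_0^{-1}\nabla\kappa_r\\0&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}\kappa_r&0\\-c_0^{-1}\kappa_r\Div&0\end{pmatrix},\quad\text{respectively}.
\]
\item $\pr^xT^\sharp=0$ and $\pr^yS^\sharp=0$. Moreover, for $W\in C_c^\alpha$ and $\varphi\in C_c^\infty$,
\[
\ip{T^\sharp}{W\otimes\Phi_2\varphi}=\ip{S^\sharp}{\Phi_1\varphi\otimes W}=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O=B_{R+5}$. Let $\mathcal X$ be the space of $F\in H^{1/2}(\R^3;\C^6)$ supported in $\overline O$. Let $\mathcal Y$ be the Hilbert space of $G$ supported in $\overline O$ with $G,\Div G\in H^{-1/2}$. Then $\cM_j\colon\mathcal X\to\mathcal Y$ and $\pi_j\colon\mathcal Y\to H^{-1/2}$ are bounded. By the ellipticity of $D$ and \eqref{eq:structure},
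\[
\norm F_{H^{1/2}}\leq C\big(\norm{\cM_jF}_{\mathcal Y}+\norm{V_j\iota F}_{H^{-1/2}}+\norm F_{H^{-1/2}}\big).
\]
The last two terms come from compact operators on $\mathcal X$. Hence $\mathcal R_j:=\cM_j\mathcal X$ is closed in $\mathcal Y$.

Put $U:=(1-\chi)\kappa_r$, acting on $\C^6$ valued functions. Both media are constant near the support of its kernel, so $Q:=(\cM_1^x-\cM_2^y)U$ is the kernel of $-[\Curl,\chi]\kappa_r$. In particular, $Q\in C_c^\infty(O\times O)$ and $Q\in\mathcal Y\otimes\mathcal Y$.

Consider a functional on $\mathcal Y$ that annihilates $\mathcal R_j$. Its restriction to $\mathcal X\subset\mathcal Y$ is represented by some $F_j\in H^{-1/2}$, and $\cM_jF_j=0$ in $O$. By Lemma~\ref{lem:regularity}, $F_j$ and $\Curl F_j$ belong to $L^2_{\rm loc}(O)$. Equality of the Cauchy data allows us to change $F_2$ inside $\Omega$ to a field $\widetilde F$ with $\cM_1\widetilde F=0$ in $O$. In $O\setminus\overline B_R$ we have $(\Delta+\omega^2)F_2=0$. The mean value property for the Helmholtz equation gives $\kappa_rF_2=m_rF_2$ on $\supp\nabla\chi$, with a constant $m_r$. Therefore
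\[
\ip Q{F_1\otimes F_2}=-m_r\ip{[\Curl,\chi]F_2}{F_1}=-m_r\ip{\cM_1(\chi\widetilde F)}{F_1}=0.
\]

Thus $Q$ is orthogonal to $\mathcal R_1^\perp\otimes\mathcal R_2^\perp$, which means that $Q\in\mathcal R_1\otimes\mathcal Y+\mathcal Y\otimes\mathcal R_2$. Using bounded right inverses of $\cM_j\colon\mathcal X\to\mathcal R_j$, we find $A\in\mathcal X\otimes\mathcal Y$ and $B\in\mathcal Y\otimes\mathcal X$ with
\[
\cM_1^x(U+A)=\cM_2^y(U+B).
\]
Set $T^\sharp:=\iota^x\pi_2^y(U+A)$ and $S^\sharp:=\pi_1^x\iota^y(U+B)$. Applying $\pi_1^x\pi_2^y$ to the last identity gives (i). Property (ii) holds because $A$, $B$ and the kernel of $\chi\kappa_r$ have compact support. Property (iii) follows from $\pr\iota=0$ and \eqref{eq:structure}.
\end{proof}

Property (i) survives when $(T^\sharp,S^\sharp)$ is replaced by $(T^\sharp-\cD_2^yZ,S^\sharp-\cD_1^xZ)$ with $Z\in\cE^{1/2,1/2}$. Our main estimate exploits this freedom. It is stated in the norms
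\[
\norm A_{(1)}:=\norm{D^yA}_{bv_1/\lambda_2},\qquad \norm B_{(2)}:=\norm{D^xB}_{bv_2/\lambda_1},\qquad \norm Z_{(3)}:=\norm Z_{ab/v_0}.
\]

\begin{proposition}[Concentration of kernels]\label{prop:concentration}
Let $\cD_j=D+V_j$, where the matrices $V_1,V_2$ have entries in $\cV$. There are $K$, $N$ and $C$ such that the following statements hold for all $0<r\leq1$.
\begin{enumerate}[(i)]
\item $C^{-1}\norm A_{v_j/\rho}\leq\norm A_{(j)}\leq C\norm A_{\rho v_j}$ for $j=1,2$.
\item If $\norm Z_{(3)}<\infty$, then $\norm Z_{1/v_0}\leq Cr\min\big(\norm{\cD_2^yZ}_{(1)},\norm{\cD_1^xZ}_{(2)}\big)$.
\item If $\norm A_{(1)}+\norm B_{(2)}<\infty$, then there is $Z$ with $\norm Z_{(3)}<\infty$ and
\[
\norm{A-\cD_2^yZ}_{(1)}+\norm{B-\cD_1^xZ}_{(2)}\leq C\norm{\cD_1^xA-\cD_2^yB}_{v_0}+1.
\]
\end{enumerate}
\end{proposition}

We fix these values of $K$ and $N$ until the end of Section~\ref{sec:uniqueness}.

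\subsection{Low regularity Liouville reduction}

For $0<\delta\leq1$, choose diagonal $h_j\in C_c^\infty(B_R)$ with $\norm{g_j-h_j}_{C^\alpha}\leq\delta$. Put $\vartheta:=e^{(h_2-h_1)/2}$, and let $t$ be the matrix obtained from $\vartheta^{-1}$ by exchanging its diagonal entries. We define
\begin{gather*}
J:=c_0^{-1}e^{-h_1/2}\,\kappa_r\,e^{-h_2/2},\\
T_0:=\begin{pmatrix}t\kappa_r&\nabla J\\0&0\end{pmatrix},\qquad
S_0:=\begin{pmatrix}\vartheta^{-1}\kappa_r&0\\-J\Div&(t-\vartheta)\kappa_r\end{pmatrix}.
\end{gather*}

\begin{lemma}[Liouville reduction]\label{lem:liouville}
There is $C$ independent of $\delta$ and $r$, and $C_\delta$ independent of $r$, such that
\[
\norm{\cD_1^xT_0-\cD_2^yS_0}_{v_0}\leq C\delta/r+C_\delta.
\]
\end{lemma}

\begin{proof}
Since $\Curl\nabla=0$ and $\Div\Curl=0$, we have
\begin{align*}
\cD_1\circ T_0&=\begin{pmatrix}(\Curl+c_1)t\kappa_r&c_1\nabla J\\-(\Div+\nabla g_1\cdot)t\kappa_r&-L_1^xJ\end{pmatrix},\\
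S_0\circ\cD_2&=\begin{pmatrix}\vartheta^{-1}\kappa_r(\Curl+c_2)&\vartheta^{-1}\kappa_r(\nabla-\nabla g_2)\\-J\Div c_2-(t-\vartheta)\kappa_r(\Div+\nabla g_2\cdot)&-L_2^yJ\end{pmatrix}.
\end{align*}
The two kernels agree for $|x|>R+1$, so multiplication by $\chi(x)$ does not change their difference. Write $U\equiv U'$ if $\norm{\chi(x)(U-U')}_{v_0}\leq C\delta/r+C_\delta$. In the following list, $V\in\cV$ depends on $x$ or on $y$, and $u$ does not depend on $r$. By Lemma~\ref{lem:model}, these kernels are $\equiv0$:
\begin{enumerate}[(a)]
\item $V\,u(x,y)\,\kappa_r(x-y)$ with $u$ smooth;
\item $u(x,y)\,\partial_l\kappa_r(x-y)$ with $|u|\leq C\delta+C_\delta|x-y|$;
\item $V\,u(x,y)\,\partial_l\kappa_r(x-y)$ with $\norm V_{\cV}\leq C\delta$ and $\norm u_{C^\alpha}\leq C$.
\end{enumerate}

By (a) and the choice of $t$, both upper left entries are $\equiv\vartheta^{-1}\kappa_r\Curl$. Next, the functions
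\[
e^{g_1(x)-h_1(x)/2-h_2(y)/2}-\vartheta^{-1}(x),\qquad e^{g_2(y)-h_1(x)/2-h_2(y)/2}-\vartheta(x)
\]
satisfy the bound in (b). Hence $c_1\nabla J\equiv\vartheta^{-1}\kappa_r\nabla$ and $J\Div c_2\equiv\vartheta\kappa_r\Div$. It follows that both upper right entries are $\equiv\vartheta^{-1}\kappa_r\nabla$, and both lower left entries are $\equiv-t\kappa_r\Div$.

For the remaining entry we use the Liouville identity with a mollified coefficient,
\[
L_j(e^{-h_j/2}u)=e^{-h_j/2}\big(\Delta u+\nabla(g_j-h_j)\cdot\nabla u\big)+(L_je^{-h_j/2})u.
\]
For $u=\kappa_r(x-y)$, the gradient term gives kernels of type (c) and the last term gives kernels of type (a). Therefore
\[
L_1^xJ\equiv c_0^{-1}e^{-h_1(x)/2-h_2(y)/2}(\Delta\kappa_r)(x-y)\equiv L_2^yJ.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let
\[
\theta:=e^{(g_2-g_1)/2}=\diag\big((\gamma_2/\gamma_1)^{1/2},(\mu_2/\mu_1)^{1/2}\big).
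\]
In this notation \eqref{eq:relation} reads $F_1=\theta F_2$.

\begin{lemma}[Relation of the Maxwell operators]\label{lem:relation}
For all $F\in C_c^\infty(\R^3;\C^6)$ we have $\cM_1(\theta F)=\theta^{-1}\cM_2F$ in the sense of distributions.
\end{lemma}

\begin{proof}
\textbf{Step 1}: \emph{Correction of the kernels.} Let $\delta\to0$, and choose $r=r(\delta)\to0$ so that $rC_\delta\to0$. All limits below refer to this choice. By Lemma~\ref{lem:exact}(ii), the kernels $T^\sharp-T_0$ and $S^\sharp-S_0$ have compact support, so their norms are finite. Apply Proposition~\ref{prop:concentration}(iii) to them. In view of Lemma~\ref{lem:exact}(i) and Lemma~\ref{lem:liouville}, we obtain $Z$ such that
\[
T:=T^\sharp-\cD_2^yZ,\qquad S:=S^\sharp-\cD_1^xZ
\]
satisfy $\cD_1^xT=\cD_2^yS$ and
\begin{equation}\label{eq:close}
\norm{T-T_0}_{(1)}+\norm{S-S_0}_{(2)}=o(1/r).
\end{equation}

We have no uniform bound for $Z$, but we can bound some of its components. Since $\pr^xT^\sharp=\pr^xT_0=0$ and $\pr^yS^\sharp=0$,
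\[
\cD_2^y\pr^xZ=-\pr^x(T-T_0),\qquad \cD_1^x\pr^yZ=-\pr^y(S-S_0)-\pr^yS_0.
\]
The only nonzero block of $\pr^yS_0$ is $(t-\vartheta)\kappa_r$. Hence $\norm{\pr^yS_0}_{(2)}\leq C$ by Lemma~\ref{lem:model}(ii) and Proposition~\ref{prop:concentration}(i). Now Proposition~\ref{prop:concentration}(ii) gives
\begin{equation}\label{eq:Zsmall}
\norm{\pr^xZ}_{1/v_0}+\norm{\pr^yZ}_{1/v_0}\to0.
\end{equation}

\textbf{Step 2}: \emph{Limits of the kernels.} We claim that
\begin{equation}\label{eq:limits}
\ip T{W\otimes\iota F}\to\ip W{\iota\theta F},\qquad \ip S{\iota F\otimes W}\to\ip{\iota\theta^{-1}F}W
\end{equation}
for $W\in C_c^\alpha(\R^3;\C^8)$ and $F\in C_c^\infty(\R^3;\C^6)$. Let $\varphi\in C_c^\infty(\R^3;\C^2)$. By Lemma~\ref{lem:exact}(iii), \eqref{eq:structure}, \eqref{eq:testZ} and \eqref{eq:Zsmall},
\begin{equation}\label{eq:gradients}
\ip T{W\otimes\Phi_2\varphi}=-\ip{\pr^yZ}{W\otimes(0,L_2\varphi)}\to0.
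\end{equation}
By linearity we may take $F=\varphi\nabla y_l$. Then $\iota F=y_l\Phi_2\varphi-\Phi_2(y_l\varphi)$, and so
\[
W\otimes\iota F=(y_l-x_l)\,W\otimes\Phi_2\varphi+(x_lW)\otimes\Phi_2\varphi-W\otimes\Phi_2(y_l\varphi).
\]
The pairings of $T$ with the last two terms tend to zero by \eqref{eq:gradients}. In the first term we may replace $T$ by $T_0$, by \eqref{eq:close}, Proposition~\ref{prop:concentration}(i) and \eqref{eq:testA}. It remains to find the limit of $\ip{[T_0,x_l]\Phi_2\varphi}W$.

The commutators $[t\kappa_r,x_l]$ and $[J,x_l]$ have norm $O(r)$ on $C^\alpha$, uniformly in $\delta$, and enlarge supports by at most $r$. Moreover,
\[
[\nabla J,x_l](c_2\varphi)=\nabla\big([J,x_l](c_2\varphi)\big)+J(c_2\varphi)\,\nabla x_l.
\]
The first term on the right is $O(r)$ in $H^{-1/2}$, and $J(c_2\varphi)\to\theta\varphi$ uniformly. This proves the first limit in \eqref{eq:limits}.

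For the second limit, exchange the roles of $x$ and $y$, and use $\Phi_1$ and $\pr^xZ$. The transpose of $S_0$ is
\[
\begin{pmatrix}\kappa_r\vartheta^{-1}&\nabla J'\\0&\kappa_r(t-\vartheta)\end{pmatrix},\qquad J'=c_0^{-1}e^{-h_2/2}\kappa_re^{-h_1/2}.
\]
The commutators of $x_l$ with $J'$ and with the diagonal blocks are again $O(r)$, and $J'(c_1\varphi)\to\theta^{-1}\varphi$ uniformly.

\textbf{Step 3}: \emph{Limit of the intertwining identity.} Let $F,G\in C_c^\infty(\R^3;\C^6)$. Write $\cD_1\iota G=\iota\cM_1G+G'$ and $\cD_2\iota F=\iota\cM_2F+F'$, where
\[
G'=(0,-\Div G-\nabla g_1\cdot G),\qquad F'=(0,-\Div F-\nabla g_2\cdot F).
\]
By Lemma~\ref{lem:exact}(iii),
\begin{align*}
\ip T{G'\otimes\iota F}&=-\ip Z{G'\otimes(\iota\cM_2F+F')},\\
\ip S{\iota G\otimes F'}&=-\ip Z{(\iota\cM_1G+G')\otimes F'}.
\end{align*}
Now test $\cD_1^xT=\cD_2^yS$ against $\iota G\otimes\iota F$. The term $\ip Z{G'\otimes F'}$ occurs on both sides and cancels. We are left with
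\begin{multline*}
\ip T{\iota\cM_1G\otimes\iota F}-\ip S{\iota G\otimes\iota\cM_2F}\\
=\ip{\pr^xZ}{G'\otimes\iota\cM_2F}-\ip{\pr^yZ}{\iota\cM_1G\otimes F'}.
\end{multline*}
Since $\cM_1G,\cM_2F\in C_c^\alpha$, the right hand side tends to zero by \eqref{eq:testZ} and \eqref{eq:Zsmall}. By \eqref{eq:limits}, the left hand side tends to $\ip{\cM_1G}{\theta F}-\ip{\theta^{-1}G}{\cM_2F}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equal parameters clearly give equal Cauchy data. Conversely, assume that the Cauchy data sets agree, and extend the parameters as in Section~\ref{sec:setting}. Since $c_1\theta=\theta^{-1}c_2$, Lemma~\ref{lem:relation} gives
\[
\Curl(\theta F)=\theta^{-1}\Curl F\qquad\text{for all }F\in C_c^\infty(\R^3;\C^6).
\]
Choose $F$ constant in $B_{R+1}$. Then each diagonal entry $\theta'$ of $\theta$ satisfies $\nabla\theta'\times e=0$ in $B_{R+1}$ for every $e\in\C^3$. Thus $\theta$ is constant in $B_{R+1}$. As $\theta=I$ outside $\Omega$, we conclude that $\theta=I$ everywhere. Hence $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$.
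\end{proof}

\section{Construction of concentrated kernels}\label{sec:division}

In this section we prove Proposition~\ref{prop:concentration}. We first divide by the symbols of the two Laplacians,
\[
p_j(\zeta):=-\zeta_j\cdot\zeta_j,\qquad j=1,2,
\]
and then treat $V_1$ and $V_2$ as perturbations. Constants in $\lesssim$ and $\approx$ are independent of $r$ \emph{and of} $N$.

\subsection{Local division}

Let $\bB_s$ be the ball of radius $s$ about the origin in $\C^6$, with points $u=(u_1,u_2)\in\C^3\times\C^3$. Let $\mathcal Q$ be the space of polynomials of degree at most two whose quadratic part is a linear combination of $u_1\cdot u_1$, $u_1\cdot u_2$ and $u_2\cdot u_2$. We give $\mathcal Q$ the Euclidean norm of the coefficients.

Such a quadratic part has rank $0$, $3$ or $6$, whereas a product of two nonzero linear forms has rank $1$ or $2$. Every nonconstant element of $\mathcal Q$ is therefore irreducible. In particular, two linearly independent elements have no common factor, and their common zero set has complex dimension at most four.

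\begin{lemma}[Local division]\label{lem:local}
The following statements hold.
\begin{enumerate}[(i)]
\item If $s>0$, $q\in\mathcal Q$ and $Z$ is holomorphic in $\bB_s$, then $\norm q\,|Z(0)|\leq C_s\norm{qZ}_{L^2(\bB_s)}$.
\item There are $s_0\in(0,1)$ and $C$ with the following property. If $q_1,q_2\in\mathcal Q$ are orthonormal and $F_1,F_2$ are holomorphic in $\bB_1$, then some $Z$ holomorphic in $\bB_{s_0}$ satisfies
\[
\sup_{\bB_{s_0}}\big(|F_1-q_2Z|+|F_2+q_1Z|\big)\leq C\norm{q_1F_1+q_2F_2}_{L^2(\bB_1)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\norm q=1$, there is a circle $\{zu\,;\,|z|=1\}\subset\bB_s$ on which $q$ has no zeros. The same circle works for all nearby polynomials. The maximum principle, the mean value inequality and compactness of the unit sphere of $\mathcal Q$ give the claim.

(ii) By compactness, it is enough to treat the pairs near a fixed orthonormal pair $(q_1^0,q_2^0)$. Choose unitary coordinates $(u',z)\in\C^5\times\C$ such that $q_1^0(0,\cdot)\not\equiv0$. Then choose $s>0$ and a ball $U'\subset\C^5$ about $0$ such that $\overline{U'}\times\{|z|\leq s\}\subset\bB_1$ and $q_1^0$ has no zeros on $\overline{U'}\times\{|z|=s\}$.

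For $q_1$ near $q_1^0$, the function $q_1(u',\cdot)$ has a fixed number $m$ of zeros in $|z|<s$. Let $P(u',z)$ be the monic polynomial in $z$ with these zeros. Its coefficients are holomorphic in $u'$ and continuous in $q_1$, and $q_1/P$ is holomorphic without zeros. By Weierstrass division, each holomorphic $F$ is congruent modulo $q_1$ to a unique polynomial in $z$ of degree less than $m$, namely
\[
F^\circ(u',z)=\frac1{2\pi i}\int_{|z'|=s}\frac{F(u',z')}{P(u',z')}\,\frac{P(u',z')-P(u',z)}{z'-z}\,dz'.
\]
We identify $F^\circ$ with its vector of coefficients.

Put $Q=q_1F_1+q_2F_2$ and $M=\norm Q_{L^2(\bB_1)}$. Then $|Q^\circ|\leq CM$ and $Q^\circ=\mathsf A(u')F_2^\circ$, where $\mathsf A$ is the matrix of multiplication by $q_2$ modulo $P$. By Cramer's rule, $|\det\mathsf A|\,|F_2^\circ|\leq CM$.

The determinant is the product of the values of $q_2(u',\cdot)$ at the zeros of $P(u',\cdot)$. For the pair $(q_1^0,q_2^0)$ it does not vanish identically, since a set of dimension at most four cannot project onto $U'$. Choose a small circle $\{zu'\,;\,|z|=1\}$ on which it has no zeros. For nearby pairs, $|\det\mathsf A|$ is bounded below on all small translates of this circle. The maximum principle gives $|F_2^\circ|\leq CM$ in a fixed neighborhood $U''$ of $0$. If $m=0$, this is trivial because $F_2^\circ=0$.

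Set $Z:=(F_2^\circ-F_2)/q_1$. Then $F_2+q_1Z=F_2^\circ$ and $q_1(F_1-q_2Z)=Q-q_2F_2^\circ$. Since $|q_1|$ is bounded below on $|z|=s$, the maximum principle in $z$ gives $|F_1-q_2Z|\leq CM$ on $U''\times\{|z|<s\}$.
\end{proof}

\subsection{Global division}

For $\Xi\in\C^6$ and $0<s\leq1$, define the \emph{cell} $\bB_s(\Xi):=\Xi+b(\Xi)\bB_s$. The point $\Xi+bu$ corresponds to
\begin{equation}\label{eq:cell}
\zeta_1+\tfrac12(au_1+bu_2),\qquad \zeta_2+\tfrac12(-au_1+bu_2).
\end{equation}
Thus $P_j(u):=p_j(\Xi+bu)$ belongs to $\mathcal Q$, and $\norm{P_j}\approx\widetilde p_j:=|p_j|+a\lambda_j$.

We call a weight $w$ \emph{slow} if $w\approx w(\Xi)$ on $\bB_1(\Xi)$, uniformly in $\Xi$, $r$ and $N$. On this cell, $\rho$ and $\zeta_+$ differ from their central values by at most $b$, and $\zeta_j$ by at most $a$. By \eqref{eq:sizes}, the weights $\rho,a,b,\lambda_j,d_0,d_j,\widetilde p_j$ are slow. So are sums, products and powers of slow weights. We put
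\[
w_0:=\frac{v_0}{\lambda_1\lambda_2},\qquad k_j:=b\lambda_jd_0d_j.
\]

\begin{proposition}[Global division]\label{prop:global}
There is $K$, depending only on $\beta$, for which the following statements hold.
\begin{enumerate}[(i)]
\item If $w$ is slow and $Z$ is entire, then $\norm Z_{a\lambda_jd_jw}\lesssim\norm{p_jZ}_w$ for $j=1,2$.
\item If $F_1,F_2$ are entire, then there is an entire $Z$ with
\[
\norm{F_1-p_2Z}_{k_1w_0}+\norm{F_2+p_1Z}_{k_2w_0}\lesssim\norm{p_1F_1+p_2F_2}_{w_0}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\beta<1/2$, the Hessian of $\psi$ as a function of $\re\Xi$ lies between two positive multiples of $Kb^{-2}I$, with constants depending only on $\beta$. Hence $\psi=\re\ell+O(K)$ on each cell, where $\ell$ is a holomorphic affine function. By applying Lemma~\ref{lem:local} to functions multiplied by $e^{-\ell}$, we may insert the factor $we^{-\psi}$ in its estimates for any slow $w$. The resulting constants depend on $K$.

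\textbf{Step 1}: \emph{One divisor.} If $|\eta_j|>8\tau$ at the center of a cell, then \eqref{eq:sizes} and $|p_j|\geq|\eta_j|^2-|\xi_j|^2$ give
\begin{equation}\label{eq:elliptic}
|p_j|\gtrsim\tau\lambda_jd_j
\end{equation}
throughout that cell. Otherwise $d_j\approx1$. In both cases $\widetilde p_j\gtrsim a\lambda_jd_j$. Lemma~\ref{lem:local}(i) yields, for fixed $0<s\leq1$,
\begin{equation}\label{eq:single}
(\widetilde p_j|Z|we^{-\psi})(\Xi)\lesssim b^{-6}\norm{p_jZwe^{-\psi}}_{L^2(\bB_s(\Xi))}.
\end{equation}
Squaring and integrating proves (i).

\textbf{Step 2}: \emph{The gain along the diagonal.} Suppose that $|\eta_1|,|\eta_2|\leq8\tau$ at $\Xi$. Then $d_1,d_2\approx1$ and $\lambda_1,\lambda_2,|\eta_+|\lesssim\tau$. We claim that
\begin{equation}\label{eq:gain}
|\sigma_1|k_1+|\sigma_2|k_2\lesssim M:=\norm{\sigma_1P_1+\sigma_2P_2}\qquad\text{for all }\sigma_1,\sigma_2\in\C.
\end{equation}
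Put $e:=\sigma_1\zeta_1-\sigma_2\zeta_2$. Expanding with \eqref{eq:cell}, we find
\[
|\sigma_1p_1+\sigma_2p_2|+a|e|+b|\sigma_1\zeta_1+\sigma_2\zeta_2|+a^2|\sigma_1+\sigma_2|+ab|\sigma_1-\sigma_2|\lesssim M.
\]
As $b\leq a$, this implies $b\lambda_j|\sigma_j|\lesssim M$. That proves \eqref{eq:gain} when $|\eta_+|\leq2\rho$.

If $|\eta_+|>2\rho$, then $|\zeta_+\cdot\zeta_+|\gtrsim|\eta_+|^2$. The identity
\[
\sigma_1\sigma_2\,\zeta_+\cdot\zeta_+=-(\sigma_1+\sigma_2)(\sigma_1p_1+\sigma_2p_2)-e\cdot e
\]
gives $|\sigma_1\sigma_2|\,|\eta_+|^2\lesssim M^2/a^2$. Hence the smaller of $|\sigma_1|\lambda_1$ and $|\sigma_2|\lambda_2$ is $\lesssim\tau M/(a|\eta_+|)$. Their difference is at most $|e|+a|\sigma_1+\sigma_2|\lesssim M/a$, so the larger one satisfies the same bound. Since $a|\eta_+|/\tau=b|\eta_+|/\rho\gtrsim bd_0$, we obtain \eqref{eq:gain}.

\textbf{Step 3}: \emph{Division in a cell.} Let $Q=p_1F_1+p_2F_2$. We may assume that $\norm Q_{w_0}<\infty$. We claim that for each $\Xi$ there is a holomorphic $Z_\Xi$ in $\bB_{s_0}(\Xi)$ that satisfies there
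\begin{equation}\label{eq:localdiv}
\big(k_1|F_1-p_2Z_\Xi|+k_2|F_2+p_1Z_\Xi|\big)w_0e^{-\psi}\lesssim M_\Xi,
\end{equation}
where $M_\Xi:=b(\Xi)^{-6}\norm{Qw_0e^{-\psi}}_{L^2(\bB_1(\Xi))}$.

If $|\eta_1|>8\tau$, take $Z_\Xi=-F_2/p_1$. The two remainders are $Q/p_1$ and $0$, and $|p_1|\gtrsim k_1$ by \eqref{eq:elliptic} and $bd_0\leq2a\leq\tau$. The case $|\eta_2|>8\tau$ is symmetric.

In the remaining case, let $q_l=\sigma_{l1}P_1+\sigma_{l2}P_2$, $l=1,2$, be an orthonormal basis of the span of $P_1,P_2$. By \eqref{eq:gain}, $|\sigma_{lj}|\lesssim1/k_j$. Define $F_1',F_2'$ by $F_j=\sigma_{1j}F_1'+\sigma_{2j}F_2'$, so that $Q=q_1F_1'+q_2F_2'$. Let $Z'$ be given by Lemma~\ref{lem:local}(ii) and set $Z_\Xi:=\det(\sigma_{lj})Z'$. Then
\begin{align*}
F_1-p_2Z_\Xi&=\sigma_{11}(F_1'-q_2Z')+\sigma_{21}(F_2'+q_1Z'),\\
F_2+p_1Z_\Xi&=\sigma_{12}(F_1'-q_2Z')+\sigma_{22}(F_2'+q_1Z'),
\end{align*}
and \eqref{eq:localdiv} follows.

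\textbf{Step 4}: \emph{Patching.} The radius $b$ varies slowly. Hence there are points $\Xi_n$ and a nonnegative partition of unity $\chi_n\in C_c^\infty(\bB_{s_0/2}(\Xi_n))$ such that the cells $\bB_1(\Xi_n)$ have bounded overlap and $|\nabla^l\chi_n|\leq Cb^{-l}$ for $l=1,2$ (see \cite[Section~1.4]{Hor03}). These bounds do not depend on $K$, $N$ or $r$.

Write $Z_n=Z_{\Xi_n}$, $M_n=M_{\Xi_n}$ and $w_*:=(\widetilde p_2k_1+\widetilde p_1k_2)w_0$. The bounded overlap gives $\sum_nb(\Xi_n)^{12}M_n^2\lesssim\norm Q_{w_0}^2$. If $\Xi\in\supp\chi_n\cap\supp\chi_m$, then $\bB_{s_0/4}(\Xi)$ lies in both $\bB_{s_0}(\Xi_n)$ and $\bB_{s_0}(\Xi_m)$. There \eqref{eq:localdiv} bounds $p_1(Z_n-Z_m)$ and $p_2(Z_n-Z_m)$, and \eqref{eq:single} gives
\[
(w_*|Z_n-Z_m|e^{-\psi})(\Xi)\lesssim M_n+M_m.
\]
Set $\widetilde Z:=\sum_n\chi_nZ_n$. On $\supp\chi_m$ we have $\bar\partial\widetilde Z=\sum_n(Z_n-Z_m)\bar\partial\chi_n$. Therefore
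\begin{equation}\label{eq:smoothdiv}
\norm{F_1-p_2\widetilde Z}_{k_1w_0}+\norm{F_2+p_1\widetilde Z}_{k_2w_0}+\norm{\bar\partial\widetilde Z}_{bw_*}\lesssim\norm Q_{w_0}.
\end{equation}

Define $\widetilde w$ by $\log\widetilde w=\sum_n\chi_n\log w_*(\Xi_n)$. Since $w_*$ is slow, $\widetilde w\approx w_*$ and $|\nabla^2\log\widetilde w|\leq Cb^{-2}$, with $C$ independent of $K$, $N$ and $r$. We now fix $K$ so large that the Levi form of $\Psi:=2\psi-2\log\widetilde w$ is at least $b^{-2}I$. Under this condition, H\"ormander's theorem \cite[Lemma~4.4.1]{Hor90} provides a solution $Y$ of $\bar\partial Y=\bar\partial\widetilde Z$ with
\[
\int|Y|^2e^{-\Psi}\,d\Xi\leq2\int|\bar\partial\widetilde Z|^2b^2e^{-\Psi}\,d\Xi.
\]
Thus $\norm Y_{w_*}\lesssim\norm Q_{w_0}$. The function $Z:=\widetilde Z-Y$ is entire, and (ii) follows from \eqref{eq:smoothdiv} and $|p_j|\leq\widetilde p_j$.
\end{proof}

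\subsection{Proof of Proposition~\ref{prop:concentration}}

We take $K$ from Proposition~\ref{prop:global} and apply that proposition entry by entry. On the Fourier--Laplace side, $D^x$ and $D^y$ are commuting matrices with
\[
|D^x|\lesssim\lambda_1,\qquad |D^y|\lesssim\lambda_2,\qquad (D^x)^2=p_1,\qquad (D^y)^2=p_2.
\]
Every estimate below has a counterpart with $x$ and $y$ exchanged. Constants may depend on $\norm{V_j}_{\cV}$.

\begin{proof}[Proof of Proposition~\ref{prop:concentration}]
(i) We have $\norm A_{(1)}\lesssim\norm A_{bv_1}$, which gives the upper bound. By Proposition~\ref{prop:global}(i),
\[
\norm A_{abd_2v_1/\lambda_2}\lesssim\norm{p_2\widehat A}_{bv_1/\lambda_2^2}\lesssim\norm A_{(1)}.
\]
Since $\lambda_2\leq2\tau d_2$, the weight on the left is at least $v_1/(2\rho)$.

(ii) Put $\epsilon:=N^{1-\alpha-\beta}$. Then $\rho^{1-\alpha}\leq\epsilon b$, and $\epsilon\to0$ as $N\to\infty$. Because $d_2v_1=1/v_0$, Proposition~\ref{prop:global}(i) gives
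\begin{equation}\label{eq:Zflat}
\norm Z_{(3)}\lesssim\norm{p_2\widehat Z}_{bv_1/\lambda_2}=\norm{D^yZ}_{(1)}.
\end{equation}
Next, $bv_1=bd_0d_1v_0\leq2ad_1v_0$ and $d_1v_2=1/v_0$. The version of \eqref{eq:slice} for $V(y)$, with the extra factor $ad_1$, yields
\begin{equation}\label{eq:Zpert}
\norm{V_2^yZ}_{(1)}\lesssim\norm{V_2^yZ}_{ad_1v_0}\lesssim\epsilon\norm Z_{abd_1v_2}=\epsilon\norm Z_{(3)}.
\end{equation}
For large $N$, these two estimates imply $\norm Z_{(3)}\lesssim\norm{\cD_2^yZ}_{(1)}$ whenever $\norm Z_{(3)}<\infty$. As $ab\geq1/r$, this proves (ii).

(iii) Let $Q:=\cD_1^xA-\cD_2^yB$ and $M:=\norm A_{(1)}+\norm B_{(2)}$. We may assume that $\norm Q_{v_0}<\infty$. Let $F_1$ and $F_2$ be the transforms of $D^yA$ and $-D^xB$. Then $p_1F_1+p_2F_2$ is the transform of
\[
D^xD^y(D^xA-D^yB)=D^xD^yQ-D^xV_1^xD^yA+D^yV_2^yD^xB.
\]
By \eqref{eq:slice} with the extra factor $1/\lambda_2$,
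\[
\norm{D^xV_1^xD^yA}_{w_0}\lesssim\norm{V_1^xD^yA}_{v_0/\lambda_2}\lesssim\epsilon\norm A_{(1)}.
\]
The term with $V_2$ is symmetric, so $\norm{p_1F_1+p_2F_2}_{w_0}\lesssim\norm Q_{v_0}+\epsilon M$.

Note that $k_1w_0=bv_1/\lambda_2$ and $k_2w_0=bv_2/\lambda_1$. Proposition~\ref{prop:global}(ii) therefore gives an entire function $\widehat Z$ with
\[
\norm{A-D^yZ}_{(1)}+\norm{B-D^xZ}_{(2)}\lesssim\norm Q_{v_0}+\epsilon M,
\]
where the left hand side is computed on the Fourier--Laplace side. By \eqref{eq:Zflat}, $\norm Z_{(3)}\lesssim\norm Q_{v_0}+M$. In particular, $\widehat Z$ is the transform of a kernel $Z\in\cE^{1/2,1/2}$.

Put $A':=A-\cD_2^yZ$ and $B':=B-\cD_1^xZ$. The operators $\cD_1^x$ and $\cD_2^y$ commute on $\cE^{1/2,1/2}$, so $\cD_1^xA'-\cD_2^yB'=Q$. By \eqref{eq:Zpert},
\[
\norm{A'}_{(1)}+\norm{B'}_{(2)}\leq C_0\norm Q_{v_0}+C_0\epsilon M,
\]
with $C_0$ independent of $N$ and $r$. Fix $N$ so large that (ii) holds and $C_0\epsilon\leq1/2$. After $n$ repetitions of this step, the sum of the two norms is at most $2C_0\norm Q_{v_0}+2^{-n}M$. Choose $n$ with $2^{-n}M\leq1$. The sum of the $n$ corrections is the required kernel $Z$.
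\end{proof}

\end{document}
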